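\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\def\R{{\mathbb R}}\def\C{{\mathbb C}}\def\T{{\mathbb T}}\def\Z{{\mathbb Z}}
\def\e{\varepsilon}\def\la{\langle}\def\ra{\rangle}
\newcommand{\sH}{\mathsf H}\newcommand{\se}{\mathsf e}\newcommand{\bd}{{\mathbf d}}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}
\begin{document}

\title[Weak KAM theory and chaos near the BO equation]{Weak KAM theory for the Benjamin--Ono equation on $\T$ and chaotic solutions of the two-depth intermediate long wave equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every invariant torus of the Benjamin--Ono equation on $\T$ survives small smoothing Hamiltonian perturbations in the following sense: near each of its points starts a solution of the perturbed equation which stays near the torus for all positive times. The torus may be large and resonant, and the perturbation may depend on time without any periodicity or decay. By the same method we prove that the intermediate long wave equation with two depths, derived by Kubota, Ko, and Dobbs, has compact invariant sets of classical solutions with positive topological entropy whenever the depths are different. The proofs combine the concavity of the Benjamin--Ono Hamiltonian in the actions, a normal form without small divisors, and minimization of the Lagrangian action.
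\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{intro}

This paper is concerned with Hamiltonian perturbations of the Benjamin--Ono (BO) equation,
\begin{equation}\label{PBO}
\partial_t u=\partial_x\big(|D|u-u^2+\nabla P(t,u)\big),\qquad x\in\T=\R/2\pi\Z ,
\end{equation}
where $D=-i\partial_x$, $\nabla$ is the $L^2$-gradient, and $u$ is real valued with mean zero.

Let us recall what is known for $P=0$. G\'erard and Kappeler \cite{GK} constructed a nonlinear Fourier transform $\Phi(u)=(\zeta_n(u))_{n\ge1}$ under which the flow rotates each $\zeta_n$ and preserves the actions $\gamma_n=|\zeta_n|^2$. With Topalov \cite{GKT} they extended it to the Sobolev space $H^s_{r,0}$ of real distributions of mean zero for all $s>-1/2$, which is the sharp range of well-posedness. Thus the phase space is the union of the compact invariant tori
$$
{\rm Iso}(v)=\{u:\gamma_n(u)=\gamma_n(v)\ \ \forall n\ge1\},
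$$
and all solutions are almost periodic.

One of the stated purposes of these coordinates is the study of perturbations. Two questions are then basic: what is left of a given torus for infinite time, and does chaos appear? KAM theory addresses the first question for non-resonant tori and quasi-periodic time dependence. We treat all tori and general time dependence, and we answer the second question for a standard model of internal waves.

\begin{definition}\label{defP}
For $r>1$ let $\mathcal B_r$ be the set of complex sequences $(\widehat u(k))_{k\ne0}$ with $\sup_k r^{-|k|}|\widehat u(k)|<1$. A smoothing perturbation is a smooth function $P:\R\times\mathcal B_r\to\C$ which is holomorphic in the second variable and real for real valued $u$. We set
$$
|P|_{r,\ell}=\max_{0\le j\le\ell}\ \sup_{\R\times\mathcal B_r}|\partial_t^jP| .
$$
\end{definition}

The norms $|P|_{r,\ell}$ are all finite if $P$ is a polynomial in finitely many Fourier coefficients, with coefficients bounded in $t$ together with their derivatives. This includes external forces which are trigonometric polynomials in $x$. By a solution of \eqref{PBO} we mean a continuous curve in $\{u\in L^2_{r,0}:\|u\|_0<r\}$ which satisfies the equation in the sense of distributions. We call it classical if it is continuous in $H^s$ for some $s>3/2$. By the usual $L^2$ estimate for differences, classical solutions are determined by their initial data.

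\begin{theorem}\label{T1}
Let $\alpha>2$, $M\ge1$, and $\ell=\lceil\alpha\rceil+2$. There exist $r,\e_0,C>0$ with the following property. Assume that $|P|_{r,\ell}\le\e\le\e_0$ and that $v\in L^2_{r,0}$ satisfies
$$
M^{-1}\le n^\alpha\gamma_n(v)\le M,\qquad\forall n\ge1 .
$$
$(i)$ There is a solution $u$ of \eqref{PBO} on $[0,\infty)$ such that $|\zeta_n(u(0))-\zeta_n(v)|\le C\sqrt\e\,|\zeta_n(v)|$ for all $n\ge1$ and, for all $t\ge0$,
\begin{equation}\label{stay}
|\gamma_n(u(t))-\gamma_n(v)|\le C\sqrt\e\,\gamma_n(v),\qquad\forall n\ge1 .
\end{equation}
$(ii)$ There is a solution on $\R$ which satisfies \eqref{stay} for all $t\in\R$.
\end{theorem}

\begin{remark}
By \eqref{stay}, these solutions have relatively compact orbits in $H^s$ for $s<\alpha/2-1$. If $P$ does not depend on $t$, item $(ii)$ gives a nonempty compact invariant set near each of the tori ${\rm Iso}(v)$ of the theorem, with one threshold $\e_0$ for all of them.
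\end{remark}

Since the data $v$ of Theorem \ref{T1} are dense as $M$ varies, one obtains a statement on the whole phase space of \cite{GKT}.

\begin{corollary}\label{C1}
Assume that $|P|_{r,\ell}<\infty$ for all $r,\ell$. Let $s>-1/2$, $v\in H^s_{r,0}$, and $\eta>0$. For all sufficiently small $\e$, equation \eqref{PBO} with perturbation $\e P$ has a classical solution on $[0,\infty)$ with
$$
\|u(0)-v\|_s<\eta,\qquad \sup_{t\ge0}\,{\rm dist}_{H^s}\big(u(t),{\rm Iso}(v)\big)<\eta .
$$
\end{corollary}

Our second main result concerns the equation derived in \cite{KKD} for long waves on a thin pycnocline between two layers of depths $\delta_1,\delta_2\in(0,\infty]$. In a suitable moving frame it reads
\begin{equation}\label{KKD}
\partial_tu=\partial_x\big(a_1D\coth(\delta_1D)u+a_2D\coth(\delta_2D)u-u^2\big),\qquad a_1,a_2>0,
\end{equation}
where $D\coth(\infty D)=|D|$. For $\delta_1=\delta_2$ this is the integrable intermediate long wave (ILW) equation, or the BO equation. In all other cases it is chaotic.

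\begin{theorem}\label{T2}
Let $a_1,a_2>0$, $0<\delta_1<\delta_2\le\infty$, and $s>3/2$. There is a compact set $\mathcal K\subset H^s_{r,0}$, invariant under the flow of \eqref{KKD} for all $t\in\R$, on which this flow has positive topological entropy.
\end{theorem}

We deduce Theorem \ref{T2} from the following criterion.

\begin{theorem}\label{T3}
For any $s>3/2$ and $\Lambda\ge1$ there is $\e_0>0$ with the following property. Let $m(D)$ be a Fourier multiplier with real even symbol $(m_k)_{k\ne0}$ satisfying
$$
0<m_1\le\e_0,\qquad |m_k|\le(\Lambda m_1)^k\quad\forall k\ge1,\qquad |m_2-m_1^2|\ge\Lambda^{-1}m_1^2 .
$$
Then $\partial_tu=\partial_x(|D|u+m(D)u-u^2)$ has a compact invariant set in $H^s_{r,0}$ with positive topological entropy.
\end{theorem}

\noindent{\bf Comments on the theorems.}
$(i)$ Theorem \ref{T1} contains no arithmetic condition. It applies, for instance, to each realization of a small, smooth, bounded random force of finite degree in $x$, although there is no damping.

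$(ii)$ Theorem \ref{T2} contains no small parameter. It implies that for $\delta_1\ne\delta_2$ the flow of \eqref{KKD} is not topologically conjugate to a family of rotations of tori, so this equation has no Birkhoff map. The solutions we construct have short spatial period and large amplitude.

$(iii)$ For the ILW equation one has $m_2/m_1^2\to1$ as the depth tends to infinity. This is the value excluded in Theorem \ref{T3}. It comes out of a computation (Lemma \ref{resonant}) which makes no reference to that equation.

$(iv)$ The theorems assert the existence of particular solutions. We do not claim that those of Theorem \ref{T1} are almost periodic or that $\mathcal K$ is hyperbolic. Perturbations which lose derivatives, such as $\partial_x(u^3)$, are not covered.

\smallskip
\noindent{\bf Method of proof.}
The difficulty in both problems is that a motion with continuous time spectrum is resonant with all of the infinitely many modes and may feed them forever. We let a variational principle choose the initial data so that this does not happen. In the eigenvalues $\lambda_n$ of the Lax operator and the conjugate angles $\phi_n$, the BO Hamiltonian is, up to sign, that of infinitely many free rotors. For a convex Hamiltonian, the $n$th momentum of an action minimizing curve is bounded by the square root of the force acting on the $n$th rotor, independently of the dimension and of the length of the time interval. For such a curve to stay away from the singularities $\gamma_n=0$ of the coordinates, this force has to be much smaller than $\gamma_n^2$, and convexity has to survive the perturbation. Both conditions fail already for $P=\e\,{\rm Re}\,\widehat u(1)$, for which the force has size $\e\gamma_n$. Our normal form (Theorem \ref{NF}) restores them. To obtain chaos, we force two slow angles at a double resonance to follow a prescribed itinerary and minimize over all the others.

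\smallskip
\noindent{\bf Related work.}
The closest earlier work is that of Bambusi and G\'erard \cite{BG}. They used the concavity of the BO Hamiltonian to prove that, under autonomous perturbations of order zero, all solutions near finite gap tori keep their actions for exponentially long times. Long time stability of small solutions under local perturbations is proved in \cite{BGr}. Non-resonant tori for such perturbations are constructed by Liu and Yuan \cite{LY} and, of infinite dimension and small amplitude, by Huang \cite{Hu}; see \cite{BGR} for Schr\"odinger equations. The ILW equation is treated as a perturbation of the BO equation in \cite{GL}.

Horseshoes for dissipative perturbations of integrable PDEs are surveyed in \cite{Li}, where the Hamiltonian case is listed as largely open. Giuliani, Guardia, Martin, and Pasquali \cite{GGMP} obtained chaotic-like motions of Hamiltonian PDEs for long finite times. Torres de Lizaur \cite{TdL} found chaos on finite dimensional invariant manifolds of the Euler equation on manifolds of high dimension.

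The variational ideas we use come from finite dimensions. Bounds for minimizers of nearly integrable convex systems go back to Bernstein and Katok \cite{BK} and Mather \cite{Ma1}, and are part of Fathi's weak KAM theory \cite{Fa}. Minimizers for general time dependence appear in \cite{EKMS}, and a version for Vlasov systems in \cite{GT}. Minimizing under constraints placed at the minima of a Poincar\'e--Melnikov function follows Mather \cite{Ma2} and Bessi \cite{Be}.

\smallskip
\noindent{\bf Organisation.}
Section \ref{S2} reviews the Birkhoff map and states the normal form, which is proved in Sections \ref{S3} and \ref{S4}. Section \ref{S5} deals with minimizers. Theorem \ref{T1} and Corollary \ref{C1} are proved in Section \ref{S6}, and Theorems \ref{T2} and \ref{T3} in Section \ref{S7}.

\smallskip
\noindent{\bf Notation.}
We write $\la x\ra=\max(1,|x|)$ and $w_n=(n+1)^{-\alpha}$. The norm of $H^s$ is $\|\cdot\|_s$, the measure on $\T$ is normalized, and $h^\sigma_+$ is the space of sequences with $\sum_{n\ge1}n^{2\sigma}|\zeta_n|^2<\infty$. On $\R^N$, $|\cdot|$ denotes the Euclidean norm and the associated operator norm, and $e_0,\dots,e_{N-1}$ is the standard basis. Constants never depend on the truncation parameter $N$.

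\section{The Birkhoff map and a normal form}\label{S2}

We first collect the known results that we use.

\begin{theorem}[\cite{GK}, \cite{GKT}, \cite{GKT2}]\label{known}
For any $s>-1/2$, $\Phi:H^s_{r,0}\to h^{s+1/2}_+$ is a real analytic diffeomorphism. It transforms $\partial_tu=\partial_x\nabla F$ into $\dot\zeta_n=i\partial_{\bar\zeta_n}(F\circ\Phi^{-1})$. One has $\|u\|_0^2=2\sum n\gamma_n$, and the BO Hamiltonian becomes
$$
\mathcal H_B=\sum_{n\ge1}n^2\gamma_n-\sum_{n\ge0}\Big(\sum_{k>n}\gamma_k\Big)^2 .
$$
\end{theorem}

Put $\zeta_0=\gamma_0=1$, $\omega_0=0$, $\omega_n=\partial_{\gamma_n}\mathcal H_B$, and $\lambda_n=n-\sum_{k>n}\gamma_k$. Then
$$
\lambda_n-\lambda_{n-1}=1+\gamma_n\quad(n\ge1),\qquad \omega_{n+1}-\omega_n=1+2\lambda_n\quad(n\ge0).
$$
We also need the inverse formula for finite gap potentials (\cite[Section 7]{GK}; see also \cite[Section 7, Appendix B]{GKT}). If $\zeta_n\ne0$ for $n\le N$ and $\zeta_n=0$ for $n>N$, then $\sum_{k\ge1}\widehat u(k)z^k=-z\partial_z\log\det(1-z\mathsf M)$, that is,
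\begin{equation}\label{trace}
\widehat u(k)={\rm tr}\,\mathsf M^k\quad(k\ge1),\qquad
\mathsf M_{nm}=\frac{\rho_n\,\zeta_{n+1}\bar\zeta_m}{\lambda_m-\lambda_n-1}\quad(0\le n,m<N).
\end{equation}
Here $\rho_n>0$ is given by
\begin{equation}\label{rho}
\rho_n^2=\frac{\lambda_n+1-\lambda_0}{\lambda_n-\lambda_0}\prod_{j\ne n}\frac{\lambda_{j-1}+1-\lambda_n}{\lambda_j-\lambda_n}\prod_{j\ne n+1}\frac{\lambda_j-\lambda_n-1}{\lambda_{j-1}-\lambda_n},
\end{equation}
where $1\le j\le N$ and the first factor is omitted for $n=0$. In the notation of \cite{GKT}, $\rho_n^2=\mu_{n+1}\kappa_n/\kappa_{n+1}$, and we have conjugated their matrix by ${\rm diag}(\sqrt{\kappa_n})$.

\smallskip
\noindent{\em The truncated system.}
Fix $\alpha>2$ and a sequence $c$ with $M^{-1}\le n^\alpha c_n\le M$. The truncated system is the Hamiltonian system on $\C^N=\{\zeta_n=0\ \forall n>N\}$ defined by the restriction of $\mathcal H_B+P\circ\Phi^{-1}$. In connection with it, $c$ stands for $(c_1,\dots,c_N)$. For $0\le n<N$ let
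$$
\phi_n=\arg(\zeta_{n+1}\bar\zeta_n),\qquad p_n=\lambda_n-\lambda_n(c),\qquad\nu_n=1+2\lambda_n(c).
$$
We have $\sum\gamma_n\,d\arg\zeta_n=\sum(n-\lambda_n)\,d\phi_n$. Hence the system with Hamiltonian $F$ reads $\dot\phi=\nabla_p\sH$, $\dot p=-\nabla_\phi\sH$ with $\sH=-F$. For $F=\mathcal H_B+R$ one gets, up to a constant,
\begin{equation}\label{rotors}
\sH=\nu\cdot p+|p|^2-R .
\end{equation}

\smallskip
\noindent{\em The extended phase space.}
We regard the products $Z_{ab}=\zeta_a\bar\zeta_b$, $0\le a,b\le N$, as independent complex variables, with $Z_{00}=1$ and $Z_{aa}=\gamma_a$. Matrices which do come from some $\zeta\in\C^N$ are called real states. The letter $d$ denotes a pair $(a,b)$ with $a\ne b$, and we put
$$
|d|=|a-b|,\quad d^+=\max(a,b),\quad\Omega_d=\omega_a-\omega_b,\quad\|Z\|_\theta=\sum_de^{-\theta|d|}|Z_d| .
$$
Given constants $\Theta$ and $K$, define for $1\le\theta\le\Theta$ the increasing family of domains
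$$
D_\theta=\big\{Z:\ \|\gamma-c\|_{\ell^1}<\theta/(8\Theta),\ \ \|Z\|_\theta<Ke^{2\theta}\big\}.
$$
To a holomorphic function $F(Z)$ we associate the vector field
\begin{equation}\label{XF}
X_F=i(JAZ-ZAJ),\qquad A_{ab}=\partial F/\partial Z_{ba},\quad A_{00}=0,
\end{equation}
where $J={\rm diag}(0,1,\dots,1)$. On real states it is induced by the Hamiltonian equations $\dot\zeta=iJA\zeta$. For $F=\mathcal H_B$ it equals $X_0=i\sum_d\Omega_dZ_d\partial_d$, where $\partial_d=\partial/\partial Z_d$.

For a unit vector $h\in\R^N$ let $\partial_h=\sum h_n\partial/\partial\lambda_n$, the variables $Z_d$ being kept fixed. We say that $F$ has {\em size} at most $\e$ if $|\partial_h^jF|\le\e$ on $D_\Theta$ for $j=0,1,2$ and all such $h$.

A {\em switching} is a smooth function $Q(\tau,t,Z)$ on $[0,1]\times\R\times D_\Theta$ which is holomorphic in $Z$, vanishes for $\tau$ near $0$, and does not depend on $\tau$ for $\tau$ near $1$. For fixed $t$, let $\varphi^\tau_t$ be the flow from time $0$ to time $\tau$ of the Hamiltonian $\mathcal H_B+Q(\tau,t+\tau-1,\cdot)$. Set
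\begin{equation}\label{defR}
\Psi_t=\varphi_t^1,\qquad R(t,Z)=\int_0^1(\partial_1Q)\big(\tau,t+\tau-1,\varphi_t^\tau(Z)\big)\,d\tau ,
\end{equation}
where $\partial_1$ is the derivative in the first argument.

\begin{theorem}\label{NF}{\sc (Normal form.)}
There are constants $\Theta,K,C_0,C,\e_1$, depending only on $\alpha$ and $M$, with the following property. Let $Q$ be a switching whose derivatives in $(\tau,t)$ of order at most $\ell=\lceil\alpha\rceil+2$ have size at most $\e\le\e_1$. Then the following holds at all real states with $p$ in the box $\mathcal I=\{|p_n|\le w_n/C_0\ \forall n\}$.

$(i)$ As a function of $(t,\phi,p)$, $R$ satisfies
$$
|R|+|\nabla_pR|+|\nabla_p^2R|\le C\e,\qquad|\partial_{\phi_n}R|\le C\e\,w_n^2 .
$$

$(ii)$ If $Q$ is real on real states, then $\Psi_t$ maps solutions of the system with Hamiltonian $\mathcal H_B+R$ to solutions of the system with Hamiltonian $\mathcal H_B+Q(1,t,\cdot)$, and
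\begin{equation}\label{Psi}
|(\Psi_t\zeta)_n-e^{i\omega_n(\zeta)}\zeta_n|\le C\e|\zeta_n| .
\end{equation}
\end{theorem}

\noindent{\em Ideas of the proof of Theorem \ref{NF}.}
The change of variables is the smooth switching on of an interaction, familiar from scattering theory, performed here in unit time. Derivatives of $R$ along the unperturbed flow fall on the switch. Hence the Taylor coefficients of $R$ in the variables $Z_d$ decay in the total frequency $\sum\Omega_{d_i}$. In effect, a factor $Z_d$ with large indices has to be accompanied by a second one, and this turns $w_n$ into $w_n^2$.

\smallskip
To apply Theorem \ref{NF} we have to extend the Fourier coefficients of $u$. Let
$$
D^+=\big\{Z:\ \max_n|\lambda_n-\lambda_n(c)|<\tfrac14,\ \ \|\gamma-c\|_{\ell^2}<1,\ \ \|Z\|_\Theta<Ke^{2\Theta}\big\}.
$$
It contains the discs of radius $1/8$ in the directions $\partial_h$ around the points of $D_\Theta$. By Cauchy's estimate, a holomorphic function bounded by $\e$ on $D^+$ thus has size at most $C\e$.

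\begin{lemma}\label{fourier}
There are holomorphic functions $U_k$ on $D^+$, $k\ne0$, which equal $\widehat u(k)$ on real states and satisfy $|U_k|\le C_*^{|k|}$, where $C_*=C_*(\alpha,M,\Theta,K)$.
\end{lemma}

\begin{proof}
In the first product of \eqref{rho}, numerator and denominator of the $j$th factor differ by $\gamma_j$. On $D^+$ their real parts have the same sign and modulus at least $|j-n|/2$. So the logarithm of this factor is bounded by $2|\gamma_j|/|j-n|$. The same holds in the second product with $|j-n-1|$, and the first factor has a bounded logarithm. By the Cauchy--Schwarz inequality, $\rho_n$ is holomorphic and bounded on $D^+$, uniformly in $n$.

We have $\mathsf M_{n,n+1}=\rho_n$, and all other denominators in \eqref{trace} have modulus at least $1/2$. Expand ${\rm tr}\,\mathsf M^k$ as a sum over closed paths of $k$ steps, and cut each path at the steps which are not of the form $n\to n+1$. The path splits into $j\ge1$ runs $b,b+1,\dots,a-1$, each contributing a factor $Z_{ab}$. Its term is therefore $Z_{d_1}\cdots Z_{d_j}$, with $\sum|d_i|=k$, times a holomorphic function of $\gamma$ bounded by $C^k$. A list of runs comes from at most $k$ paths. This defines $U_k$ for $k\ge1$, with $|U_k|\le kC^ke^{\Theta k}\sum_{j\le k}\|Z\|_\Theta^j$. Finally set $U_{-k}(Z)=U_k(Z^T)$.
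\end{proof}

\section{Proof of the normal form. Part 1}\label{S3}

In this section $K\ge1$ is arbitrary and $t$ is fixed. We prove the following estimates on the extended phase space.

\begin{proposition}\label{P1}
If $\Theta=\Theta(\alpha)$ is large and $\e_1=\e_1(\alpha,M,K)$ is small, then
$$
R,\qquad X_0^{\ell-2}R,\qquad\partial_hR,\qquad X_0^{\ell-2}\partial_hR,\qquad\partial_h^2R
$$
are bounded by $C\e$ on $D_1$, uniformly in the unit vector $h$.
\end{proposition}

We begin with three observations. First, if $|F|\le\e$ on $D_\theta$, then by Cauchy's estimate
\begin{equation}\label{cauchy}
|\partial F/\partial Z_{ab}|\le C\e\,e^{-\theta|a-b|}\quad\text{on }D_{\theta-1}.
\end{equation}
Second, if $|F|\le\e$ on $D_\Theta$, then \eqref{XF} and \eqref{cauchy} give
\begin{equation}\label{field}
\sum_{a,b}e^{-\theta|a-b|}|(X_F)_{ab}|\le C\e\quad\text{on }D_\theta,\qquad\theta\le\Theta-1 .
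\end{equation}
Third, $|{\rm Im}\,\Omega_d|\le|d|$ on $D_\Theta$. Write $Q_\tau=Q(\tau,t+\tau-1,\cdot)$ and let $\varphi^{\tau',\tau}$ be the flow of $X_0+X_{Q_\tau}$ from $\tau$ to $\tau'\ge\tau$. By \eqref{field}, the quantities $\|\gamma-c\|_{\ell^1}$ and $\|Z\|_{\theta+\tau'-\tau}$ grow along this flow at a rate at most $C\e$. Hence, for small $\e$,
\begin{equation}\label{flow}
\varphi^{\tau',\tau}(D_\theta)\subset D_{\theta+\tau'-\tau},\qquad\theta\le\Theta-2 .
\end{equation}

We expand holomorphic functions as $F=\sum_{j\ge0}\sum_\bd F_\bd(\gamma)Z_{d_1}\cdots Z_{d_j}$, with $F_\bd$ symmetric in $\bd=(d_1,\dots,d_j)$. Put $|\bd|=\sum|d_i|$ and $\Omega_\bd=\sum\Omega_{d_i}$.

\begin{lemma}\label{coef}
Let $m\ge1$. If $|F|+|X_0^mF|\le\e$ on $D_\theta$, then
\begin{equation}\label{coefbound}
|F_\bd|\le\e\,(Ke^{2\theta-1})^{-j}e^{-\theta|\bd|}\la\Omega_\bd\ra^{-m}.
\end{equation}
If moreover $\theta\ge2$, then $\sum_d|\partial_dF|^2\le C\e^2$ on $D_{\theta-1}$.
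\end{lemma}

\begin{proof}
For fixed $\gamma$, the homogeneous parts of a bounded holomorphic function on the ball $\|Z\|_\theta<Ke^{2\theta}$ obey the same bound as the function. Passing to the symmetric $j$-linear form costs a factor $j^j/j!\le e^j$. Since $(X_0^mF)_\bd=(i\Omega_\bd)^mF_\bd$, this gives \eqref{coefbound}.

For fixed $a-b$, the numbers ${\rm Re}\,\Omega_{ab}$ are $1$-separated. Hence $\sum_de^{-2|d|}\la\Omega_d+x\ra^{-2}\le C$ for all $x\in\C$. By Minkowski's inequality, the $\ell^2$-norm of $(\partial_dF)_d$ is at most $C\e\sum_jj(Ke^{2\theta-1})^{-j}\|Z\|_\theta^{j-1}$, which is bounded by $C\e$ on $D_{\theta-1}$.
\end{proof}

We write $F=O_m$ if $F(\tau,Z)$ is holomorphic in $Z$, vanishes for $\tau$ near $1$, and satisfies $|\partial_\tau^jF|\le C\e$ on $[0,1]\times D_{\Theta-\theta_0}$ for $j\le m$. The loss $\theta_0$ may grow from line to line, but it depends only on $\ell$. At the end we choose $\Theta$ to exceed all these losses by at least $2$. Let $\mathcal T=\partial_\tau+X_0+X_{Q_\tau}$.

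\begin{lemma}\label{transport}
Let $m\le\ell$. If $F$ vanishes for $\tau$ near $1$ and $\mathcal TF=O_m$, then $F=O_m$. If $m\ge1$, then also $X_0F=O_{m-1}$.
\end{lemma}

\begin{proof}
We have $F(\tau,Z)=-\int_\tau^1(\mathcal TF)(\tau',\varphi^{\tau',\tau}Z)\,d\tau'$, which is bounded by $C\e$ in view of \eqref{flow}. Next,
$$
\mathcal T\partial_\tau^jF=\partial_\tau^j\mathcal TF-\sum_{i=1}^j\binom jiX_{\partial_\tau^iQ_\tau}\partial_\tau^{j-i}F .
$$
So the first claim follows by induction from \eqref{cauchy} and \eqref{field}. The second follows from $X_0F=\mathcal TF-\partial_\tau F-X_{Q_\tau}F$.
\end{proof}

\noindent{\em Proof of Proposition \ref{P1}.}
Let $f(\tau,\cdot)=(\partial_1Q)(\tau,t+\tau-1,\cdot)$ and $F(\tau,Z)=\int_\tau^1f(\tau',\varphi^{\tau',\tau}Z)\,d\tau'$. Then $R=F(0,\cdot)$, $\mathcal TF=-f$, and $\partial_h^jf=O_{\ell-1}$ for $j\le2$. By Lemma \ref{transport}, $F=O_{\ell-1}$.

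The matrix $g=\partial_hZ$ is diagonal, with entries $g_0=0$ and $g_a=h_a-h_{a-1}$, where $h_N=0$. Thus $\sum g_a^2\le4$. By \eqref{XF},
$$
[\partial_h,\mathcal T]=Y+X_{\partial_hQ_\tau}+B,\qquad
[\partial_h,[\partial_h,\mathcal T]]=X_{\partial_h^2Q_\tau}+2B' .
$$
Here $Y=i\sum_d(\partial_h\Omega_d)Z_d\partial_d$, $B=i(JAg-gAJ)$ with the matrix $A$ of $Q_\tau$, and $B'$ is the same expression for $\partial_hQ_\tau$.

Since $|\partial_h\Omega_d|\le2|d|$, \eqref{cauchy} and \eqref{field} show that $Y$ and the fields $X_{\partial_h^jQ_\tau}$ map $O_m$ to $O_m$. The fields $B$ and $B'$ have zero diagonal. By \eqref{cauchy}, their entries and the $\tau$-derivatives of these are bounded by $C\e e^{-|d|}(|g_a|+|g_b|)$, and hence by $C\e$ in $\ell^2$. By Lemma \ref{coef}, $B$ and $B'$ therefore map any $\tilde F=O_m$ with $X_0\tilde F=O_{m-1}$ to $O_{m-1}$. Now apply Lemma \ref{transport} to
\begin{align*}
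\mathcal T\partial_hF&=-\partial_hf-[\partial_h,\mathcal T]F,\\
\mathcal T\partial_h^2F&=-\partial_h^2f-2[\partial_h,\mathcal T]\partial_hF-[\partial_h,[\partial_h,\mathcal T]]F .
\end{align*}
We obtain first $\partial_hF=O_{\ell-2}$ and then $\partial_h^2F=O_{\ell-3}$.

For $\tau$ near $0$ one has $\partial_\tau F+X_0F=0$, so that $X_0^mR=(-\partial_\tau)^mF(0,\cdot)$. Since $Y=[\partial_h,X_0]$ commutes with $X_0$, we also have $X_0^m\partial_hR=\partial_hX_0^mR-mYX_0^{m-1}R$. Taking $m=\ell-2$ completes the proof. \hfill$\square$

\section{Proof of the normal form. Part 2}\label{S4}

We now restrict to real states. Choose $C_0$ so large that $p\in\mathcal I$ implies $c_n/2\le\gamma_n\le2c_n$ and $\|\gamma-c\|_{\ell^1}<1/(8\Theta)$.

\begin{lemma}\label{conv}
Let $\mathfrak m_d=e^{-|d|}|Z_d|$. There is $C_1=C_1(\alpha,M)\ge1$ such that, for $p\in\mathcal I$ and $x\in\R$,
$$
\sum_d\mathfrak m_d\le C_1,\qquad\sum_d\frac{\mathfrak m_d}{\la x+\Omega_d\ra^{\alpha}}\le\frac{C_1}{\la x\ra^{\alpha}},\qquad\frac{\mathfrak m_d}{\la\Omega_d\ra^{\alpha}}\le C_1e^{-|d|/2}w_{d^+}^2 .
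$$
\end{lemma}

\begin{proof}
Since $|\lambda_n-n|\le C$, we have $\big||\Omega_d|-|d|(a+b)\big|\le C|d|$. It follows that
$$
C^{-1}(1+d^+)\le\la\Omega_d\ra\le C|d|(1+d^+).
$$
Moreover $\mathfrak m_d\le Ce^{-|d|}\sqrt{w_aw_b}\le Ce^{-3|d|/4}w_{d^+}$. This gives the first and third inequalities, and also $\mathfrak m_d\le Ce^{-|d|/2}\la\Omega_d\ra^{-\alpha}$. For the second inequality, note that one of $\la\Omega_d\ra$ and $\la x+\Omega_d\ra$ is at least $\la x\ra/2$. The power $-\alpha$ of the other has a bounded sum for fixed $a-b$, because the $\Omega_d$ are then $1$-separated.
\end{proof}

\noindent{\em Proof of Theorem \ref{NF}$(i)$.}
Take $K=2C_1$. Then the real states with $p\in\mathcal I$ lie in $D_1$. For $F=R$ or $F=\partial_hR$ put
$$
T_d(F)=\sum_{j\ge1}j^2\sum_{d_2,\dots,d_j}|F_{d,d_2,\dots,d_j}|\,|Z_dZ_{d_2}\cdots Z_{d_j}| .
$$
By Proposition \ref{P1}, \eqref{coefbound} holds with $\theta=1$ and $m=\ell-2\ge\alpha$. Summing successively over $d_j,\dots,d_2$ by Lemma \ref{conv}, we get
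\begin{equation}\label{Td}
T_d(F)\le C\e\sum_jj^22^{-j}\,\mathfrak m_d\la\Omega_d\ra^{-\alpha}\le C\e\,e^{-|d|/2}w_{d^+}^2 .
\end{equation}
One has $\partial_{\phi_n}Z_d=\pm iZ_d$ if $d^+-|d|\le n<d^+$, and $\partial_{\phi_n}Z_d=0$ otherwise. Summing \eqref{Td} over these $d$ gives $|\partial_{\phi_n}R|\le C\e w_n^2$.

At fixed $\phi$, the derivative $h\cdot\nabla_p$ equals $\partial_h+\sum_d\xi_dZ_d\partial_d$, where $\xi_{ab}=\frac12(g_a/\gamma_a+g_b/\gamma_b)$. With $\bar\xi_d=C(|g_a|+|g_b|)/w_{d^+}$ we have $|\xi_d|\le\bar\xi_d$ and $|\partial_h\xi_d|\le\bar\xi_d^{\,2}$. Differentiate the series of $R$ term by term and use $(\sum_{i\le j}\xi_{d_i})^2\le j\sum_i\xi_{d_i}^2$. This yields
\begin{align*}
|h\cdot\nabla_pR|&\le|\partial_hR|+\sum_d\bar\xi_dT_d(R),\\
|(h\cdot\nabla_p)^2R|&\le|\partial_h^2R|+2\sum_d\bar\xi_dT_d(\partial_hR)+2\sum_d\bar\xi_d^{\,2}T_d(R).
\end{align*}
By Proposition \ref{P1}, \eqref{Td}, and $\sum g_a^2\le4$, both right hand sides are at most $C\e$. \hfill$\square$

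\medskip
\noindent{\em Proof of Theorem \ref{NF}$(ii)$.}
On real states, $\varphi_t^\tau$ is now a Hamiltonian flow in $\C^N$. By variation of constants, $\partial_t\Psi_t=d\Psi_t\,X_{G_t}$ with $G_t=\int_0^1(\partial_2Q)\circ\varphi_t^\tau\,d\tau$. The transformed Hamiltonian is thus $(\mathcal H_B+Q(1,t,\cdot))\circ\Psi_t-G_t$. The energy identity along $\varphi_t^\tau$ reads
$$
(\mathcal H_B+Q(1,t,\cdot))\circ\Psi_t=\mathcal H_B+\int_0^1(\partial_1Q+\partial_2Q)\circ\varphi_t^\tau\,d\tau .
$$
Hence the transformed Hamiltonian is $\mathcal H_B+R$.

Along $\varphi_t^\tau$ we have $\dot\zeta_a=i\omega_a\zeta_a+i\sum_bA_{ab}\zeta_b$ with $|A_{ab}|\le C\e e^{-|a-b|}$. By Gronwall's lemma, $\max_a|\zeta_a|/\sqrt{w_a}$ stays bounded, so the last sum is $O(\e\sqrt{w_a})$. Therefore $|\dot\gamma_k|\le C\e w_k$ and, as $\alpha>2$, $|\dot\omega_a|\le2\sum k|\dot\gamma_k|\le C\e$. This proves \eqref{Psi}. \hfill$\square$

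\section{Minimizers and their limits}\label{S5}

\noindent{\em The Lagrangian.}
Let $\sH(t,q,p)$ be smooth for $t\in\R$, $q\in\R^N$, and $p$ in a box $\prod[-r_n,r_n]$. Assume that $\sH$ and $\nabla_p\sH$ are bounded, that $\sH$ has period $T_n\le T_*$ in $q_n$, and that
$$
\nabla_p^2\sH\ge\tfrac12,\qquad|\partial_{q_n}\sH|\le f_n^2
$$
with $f_n>0$. Take any $v_*>\max_n\sup|\partial_{p_n}\sH|$ and define, the maximum being over the box,
\begin{equation}\label{L}
L(t,q,v)=\max_p\big(p\cdot v-\sH(t,q,p)\big)+\sum_n(|v_n|-v_*)_+^2 .
\end{equation}
The maximizer $p^*$ is unique and $2$-Lipschitz in $v$. Hence $L$ is $C^1$, it is convex with quadratic growth in $v$, the gradient $\nabla_vL$ is $4$-Lipschitz in $v$, and $\nabla_qL=-\nabla_q\sH(t,q,p^*)$. The direct method in $H^1$ thus applies to the action $\int L\,dt$. The momentum $p=\nabla_vL$ of a critical curve satisfies $\dot p=\nabla_qL$.

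If $|v_n|>v_*$, then $p_n^*=r_n\,{\rm sign}\,v_n$, so that $|\partial_{v_n}L|\ge r_n$. Consequently, {\em a critical curve whose momentum stays in the interior of the box solves Hamilton's equations for $\sH$}.

\begin{lemma}\label{min}
There is $C=C(T_*)$ such that the following holds for any $H^1$ curve $q:[t_0,t_1]\to\R^N$ and any $n$.

$(i)$ If $q$ minimizes the action among the curves with the same initial point which differ from it only in the $n$th coordinate, then $|p_n|\le Cf_n$ on $[t_0,t_1]$.

$(ii)$ Assume that the oscillation of $\sH$ in $q_n$ is at most $o_n^2$, with $o_n>0$. Then one can change the $n$th coordinate of $q$ so that it has any prescribed initial value, increasing the action by at most $Co_n$.
\end{lemma}

\begin{proof}
For an interval $I$, let $\vartheta_I$ be $0$ before $I$, $1$ after $I$, and affine on $I$. Let $\bar p_n$ be the mean of $p_n$ on $I$.

$(i)$ We have $|\dot p_n|\le f_n^2$ and, since the endpoint is free, $p_n(t_1)=0$. This settles the times $t\ge t_1-1/f_n$. For other $t$ let $I=[t,t+1/f_n]$ and add $a\vartheta_I$ to $q_n$, with $a=\pm T_n$. By periodicity, only the action on $I$ changes. Minimality gives
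$$
0\le a\bar p_n+2a^2f_n+|a|f_n .
$$
Thus $|\bar p_n|\le(2T_*+1)f_n$. Finally $|p_n(t)-\bar p_n|\le f_n$.

$(ii)$ The oscillation of $L$ in $q_n$ is at most $o_n^2$. If $t_1-t_0\le1/o_n$, add a constant to $q_n$. Otherwise let $I=[t_0,t_0+1/o_n]$ and add $a(1-\vartheta_I)$ and a multiple of $T_n$. Here $a\in[-T_n,T_n]$ is prescribed modulo $T_n$, so we may choose it with $a\bar p_n\ge0$. The action increases by at most $-a\bar p_n+2a^2o_n+o_n$.
\end{proof}

\noindent{\em Removing the truncation.}
From now on we take $r>2C_*$ so large that $\|u\|_0\le r/2$ whenever $\gamma_n(u)\le4c_n$ for all $n$.

\begin{lemma}\label{limit}
Let $|P|_{r,0}<\infty$. Let $\zeta^N$ be solutions of the truncated systems on intervals which exhaust an interval $I$, with $|\zeta^N_n|^2\le4c_n$. Then a subsequence of $u^N=\Phi^{-1}(\zeta^N)$ converges, locally uniformly on $I$ and in $H^s$ for all $s<\alpha/2-1$, to a solution of \eqref{PBO}.
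\end{lemma}

\begin{proof}
The set $\{|\zeta_n|^2\le4c_n\ \forall n\}$ is compact in $h_+^{s+1/2}$, and each $\dot\zeta_n^N$ is bounded uniformly in $N$. So Ascoli's theorem applies. Let $\pi_N$ be the projection onto $\C^N$. By Theorem \ref{known},
$$
\partial_tu^N=\partial_x\big(|D|u^N-(u^N)^2\big)+d\Phi(u^N)^{-1}\pi_N\,d\Phi(u^N)\,\partial_x\nabla P(t,u^N).
$$
Since $u^N$ converges in $L^2$ and $\pi_N\to1$ strongly, we can pass to the limit.
\end{proof}

\section{Proofs of Theorem \ref{T1} and Corollary \ref{C1}}\label{S6}

Fix a smooth real function $\chi$ on $[0,1]$, equal to $0$ near $0$ and to $1$ near $1$.

\medskip
\noindent{\em Proof of Theorem \ref{T1}.}
Let $c_n=\gamma_n(v)$. By Lemma \ref{fourier}, the switching $Q=\chi(\tau)P(t,(U_k)_{k\ne0})$ satisfies the hypotheses of Theorem \ref{NF} with $C\e$ in place of $\e$. Hence, for small $\e$, the Hamiltonian \eqref{rotors} satisfies the assumptions of Section \ref{S5} on the box $\mathcal I$, with $q=\phi$ and $f_n=C\sqrt\e\,w_n$.

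Minimize the action on $[0,N]$ with prescribed initial point and free endpoint. By Lemma \ref{min}$(i)$,
$$
|p_n(t)|\le C\sqrt\e\,w_n,\qquad 0\le n<N,\quad0\le t\le N .
$$
For small $\e$ the momentum is therefore interior to $\mathcal I$, and the minimizer defines a solution $z(t)$ of the system with Hamiltonian $\mathcal H_B+R$. By Theorem \ref{NF}$(ii)$, $\zeta^N(t)=\Psi_t(z(t))$ solves the truncated system, and $\big||\zeta_n^N(t)|^2-c_n\big|\le C\sqrt\e\,c_n$ for $n\le N$.

Prescribe the initial point so that $e^{i\omega_n(c)}z_n(0)$ has the same argument as $\zeta_n(v)$. Since $|\omega_n(z)-\omega_n(c)|\le2\sum|p_k|\le C\sqrt\e$, estimate \eqref{Psi} gives $|\zeta_n^N(0)-\zeta_n(v)|\le C\sqrt\e\,|\zeta_n(v)|$. Lemma \ref{limit} now yields $(i)$. For $(ii)$, minimize on $[-N,N]$ instead. \hfill$\square$

\medskip
\noindent{\em Proof of Corollary \ref{C1}.}
Take $\alpha>\max(5,2s+2)$. The sequences $\zeta'$ for which $n^\alpha|\zeta_n'|^2$ is bounded above and below by positive constants are dense in $h_+^{s+1/2}$. Apply Theorem \ref{T1}$(i)$ to $\Phi^{-1}(\zeta')$, where $\zeta'$ is such a sequence close to $\Phi(v)$. The solution is classical because $\alpha>5$. For small $\e$, $\Phi(u(0))$ is close to $\Phi(v)$, and $\Phi(u(t))$ is close to the compact set $\Phi({\rm Iso}(v))$, uniformly in $t\ge0$. The claim follows from the continuity of $\Phi^{-1}$. \hfill$\square$

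\section{Proofs of Theorem \ref{T2} and Theorem \ref{T3}}\label{S7}

Most of this section is devoted to Theorem \ref{T3}. Fix $\alpha>2s+2$ and write $m_1=\e$ and $m_k=\e^kb_k$. Then $b_1=1$, $|b_k|\le\Lambda^k$, $|b_2-1|\ge1/\Lambda$, and the perturbation is
$$
P=\sum_{k\ge1}\e^kb_kW_k,\qquad W_k=U_kU_{-k}.
$$
We work near a torus with
$$
c_1=c_2=1,\qquad c_3=3,\qquad0<c_4\ll1,\qquad n^{-\alpha}\le c_n\le2n^{-\alpha}\quad(n\ge5),
$$
where $1,c_4,c_5,\dots$ are rationally independent. We choose first $c_4$ small, then an integer $n_1\ge5$ large, and finally $\e$ small. Throughout, $N\ge n_1$.

On this torus $\lambda_n-\lambda_0=0,2,4,8$ for $n=0,1,2,3$. Consider the integer vectors
\begin{equation}\label{harm}
j=e_a+e_{a'}-e_b-e_{b'} .
\end{equation}
For these, $j\cdot\nu$ does not depend on $N$. If $j\cdot\nu=0$, then $j$ is supported in $\{0,1,2,3\}$ by rational independence. By inspection, $j$ is then one of $0$, $\pm k^1$, $\pm k^2$, where
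$$
k^1=e_0-2e_1+e_2,\qquad k^2=e_0-2e_2+e_3 .
$$

\smallskip
\noindent{\em The resonant terms.}
By \eqref{trace}, $U_1=-\sum\rho_nZ_{n+1,n}$. Define
$$
\mathcal N=\sum_n\rho_n^2Z_{n+1,n}Z_{n,n+1},\qquad
G=\sum_{n\ne m}\frac{\rho_n\rho_m\,Z_{n+1,n}Z_{m,m+1}}{2i(\lambda_n-\lambda_m)} .
$$
These functions are bounded on $D^+$ and real on real states, and $X_0G=W_1-\mathcal N$. On real states $\mathcal N$ depends only on $p$. We use the switching
$$
Q=\chi P+\e\chi'G ,
$$
whose second term is a counterdiabatic correction as in \cite{Ber}. Theorem \ref{NF}$(i)$ applies for all complex $\e$ in a disc independent of $N$, and $R=\sum_{j\ge1}\e^jR_j$ is holomorphic there. Let $\varphi_0^\tau$ now denote the flow of $X_0$. An integration by parts gives
$$
R_1=\int_0^1(\chi'W_1+\chi''G)\circ\varphi_0^\tau\,d\tau=\int_0^1\chi'\,(W_1-X_0G)\circ\varphi_0^\tau\,d\tau=\mathcal N .
$$
By Cauchy's estimates in $\e$, $\mathcal N$ and $R_2$ satisfy the bounds of Theorem \ref{NF}$(i)$ with $C$ in place of $C\e$, and
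\begin{equation}\label{expand}
R=\e\mathcal N(p)+\e^2R_2+O(\e^3),\qquad|\partial_{\phi_n}R|\le C\e^2w_n^2 .
\end{equation}

\begin{lemma}\label{resonant}
The function $R_2$ contains only harmonics $e^{ij\cdot\phi}$ with $j$ of the form \eqref{harm}. At $p=0$, the sum of the terms with $j\cdot\nu=0$ is
$$
\bar R_2=A_0+A_1\cos(k^1\cdot\phi)+A_2\cos(k^2\cdot\phi).
$$
Here $A_1/(1-b_2)$ and $\mu/\sqrt{c_4}$, where $\mu=A_2/A_1$, lie between two positive absolute constants.
\end{lemma}

\begin{proof}
With $\tilde\chi(\tau)=\int_0^\tau\chi$ we have
$$
\int_0^\tau(\chi W_1+\chi'G)\circ\varphi_0^{\tau'}d\tau'=(\chi G+\tilde\chi\mathcal N)\circ\varphi_0^\tau .
$$
Expanding the flow in \eqref{defR} to first order in $\e$ therefore gives
$$
R_2=\int_0^1\Big(\chi'b_2W_2+X_{\chi G+\tilde\chi\mathcal N}(\chi'W_1+\chi''G)\Big)\circ\varphi_0^\tau\,d\tau .
$$
This proves the first claim. We have $X_GG=0$, and the terms with $X_{\mathcal N}$ contain only harmonics $e_a-e_b$. So at $p=0$ the coefficients of $k^1$ and $k^2$ in $R_2$ are those in $b_2W_2+\frac12X_GW_1$.

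Write $U_1=-\sum\beta_ne^{i\phi_n}$ with $\beta_n=\rho_n\sqrt{\gamma_n\gamma_{n+1}}$. Regrouping the factors in \eqref{rho}, one finds
\begin{equation}\label{beta}
\beta_n^2=\Big(1-\frac1{\lambda_N-\lambda_n}\Big)\prod_{0\le m<N,\ m\ne n}\Big(1-\frac1{(\lambda_m-\lambda_n)^2}\Big).
\end{equation}
Thus $\partial_{p_m}\log\beta_n=\Gamma(\lambda_m-\lambda_n)$ for $m\ne n$, where $\Gamma(x)=1/(x(x^2-1))$.

Each of $k^1,k^2$ has the form $j=k+l$ with $k=e_a-e_b$, $l=e_{a'}-e_b$, and $\lambda_{a'}-\lambda_b=\lambda_b-\lambda_a=:\Delta$. Put $\Pi=\beta_a\beta_b^2\beta_{a'}$. By \eqref{trace}, the coefficients of $e^{i(\phi_a+\phi_{a'})}$ and $e^{2i\phi_b}$ in $U_2$ are $-2\beta_a\beta_{a'}/(4\Delta^2-1)$ and $\beta_b^2$. So the coefficient of $e^{ij\cdot\phi}$ in $W_2$ is $-2\Pi/(4\Delta^2-1)$.

Next, $X_GW_1=\nabla_\phi G\cdot\nabla_pW_1-\nabla_pG\cdot\nabla_\phi W_1$. The harmonic $k$ of $W_1$ has coefficient $\beta_a\beta_b$, and the harmonic $l$ of $G$ has coefficient $\beta_{a'}\beta_b/(i\,l\cdot(\nu+2p))$. Together they contribute
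\begin{multline*}
\frac\Pi{l\cdot\nu}\Big(l\cdot\nabla_p\log(\beta_a\beta_b)-k\cdot\nabla_p\log(\beta_{a'}\beta_b)+\frac{2\,k\cdot l}{l\cdot\nu}\Big)\\
=\frac\Pi{2\Delta}\Big(2\Gamma(2\Delta)+\frac1\Delta\Big)=\frac{2\Pi}{4\Delta^2-1}.
\end{multline*}
Exchanging $k$ and $l$ gives the same value, and there are no other contributions. Hence the coefficient of $e^{ij\cdot\phi}$ in $R_2$ is
$$
\frac{2(1-b_2)\,\beta_a\beta_b^2\beta_{a'}}{4\Delta^2-1}.
$$
By \eqref{beta}, the numbers $\beta_0,\beta_1,\beta_2$, and $\beta_3/\sqrt{c_4}$ lie between two positive absolute constants.
\end{proof}

\noindent{\em Reduction to two slow angles.}
Let $R_2'$ be the average of $R_2(\cdot,0)$ over the angles $\phi_n$, $n\ge n_1$. Then $|R_2(\cdot,0)-R_2'|\le Cn_1^{1-2\alpha}$. There is a trigonometric polynomial $\Sigma(\phi_0,\dots,\phi_{n_1-1})$ with $\nu\cdot\nabla\Sigma=R_2'-\bar R_2$. Its coefficients are bounded independently of $N$, since only finitely many fixed divisors occur. Let $p_*$ be the orthogonal projection of $\frac\e2\nabla\mathcal N(0)$ onto the plane spanned by $k^1$ and $k^2$. In \eqref{rotors} we make the canonical substitution $p\mapsto p+p_*+\e^2\nabla\Sigma(\phi)$. By \eqref{expand}, for $|p_n|\le C\e^{3/4}w_n$ and up to a constant, the Hamiltonian becomes
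$$
\nu'\cdot p+|p|^2-\e^2\bar R_2+O(\e^2n_1^{1-2\alpha})+O_{n_1}(\e^{5/2}).
$$
Here $\nu'=\nu-\e\nabla\mathcal N(0)+2p_*$ is orthogonal to $k^1$ and $k^2$.

We have $|k^1|^2=|k^2|^2=6$ and $k^1\cdot k^2=-1$. Complete $e_0'=k^1/\sqrt6$ and $e_1'=(6k^2+k^1)/\sqrt{210}$ to an orthonormal basis of $\R^4$ consisting of multiples of integer vectors, and put $e_n'=e_n$ for $n\ge4$. Introduce the variables
$$
q_n=\sqrt6\,e_n'\cdot\phi,\qquad p=\e\sqrt{|A_1|/2}\,\sum_n\eta_ne_n',\qquad z=(x,y)=(q_0,q_1).
$$
Then $k^1\cdot\phi=x$ and $k^2\cdot\phi=\kappa y-x/6$, with $\kappa=\sqrt{35}/6$. Divide the Hamiltonian by $\e^2|A_1|$, multiply time by $\e\sqrt{12|A_1|}$, and translate $z$ according to the sign of $1-b_2$. On the box $|\eta_n|\le\e^{-1/4}w_n$ we obtain the autonomous Hamiltonian
\begin{equation}\label{slow}
\sH=\bar\nu\cdot\eta+\tfrac12|\eta|^2+V(z)+\mathsf E(q,\eta),\qquad V=\cos x-1-\mu\cos(\kappa y-x/6),
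\end{equation}
where $\bar\nu_0=\bar\nu_1=0$. Its periods are bounded by an absolute constant.

For small $\e$ one has $\nabla^2_\eta\sH\ge\frac12$ and $|\mathsf E|\le Cn_1^{1-2\alpha}$. By \eqref{expand}, $|\partial_{q_n}\sH|\le Cw_n^2$ for $n\ge n_1$, with $C$ independent of $n_1$, and $|\partial_{q_n}\sH|\le C(n_1)$ for $n<n_1$. So we may take $o_n=Cn_1^{1/2-\alpha}$ for $2\le n<n_1$ and $o_n=Cw_n$ for $n\ge n_1$ in Lemma \ref{min}$(ii)$. We fix $n_1$ so large that
\begin{equation}\label{small}
|\mathsf E|\le\mu^2,\qquad\sum_{n\ge2}o_n\le\mu^2 .
\end{equation}
From now on, $C$ denotes absolute constants. The constants $C'$ may depend on $\alpha,\Lambda,c,n_1$, but not on $\e$, $N$, or the sequence $\sigma$ below.

\smallskip
\noindent{\em Gates.}
Let $\se(x)=e^{-ix/6}$, let $x_*(t)=4\arctan e^t$ be the separatrix of the pendulum, and let $f=\frac d{dt}\se(x_*)$. This function is nonzero and decays exponentially, so its Fourier transform has isolated zeros. We can thus fix $v_0>0$ such that, with $\varpi=\kappa v_0$,
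$$
\mathcal M=-\frac1{i\varpi}\int_\R e^{i\varpi t}f(t)\,dt\ne0 .
$$
Let $\varrho=(v_0^2-2V)^{1/2}$, so that $\varrho|dz|$ is the Jacobi metric at energy $v_0^2/2$. Fix $y_0$ with $e^{i\kappa y_0}\se(-2\pi)\mathcal M<0$. For any $\sigma\in\{0,1\}^\Z$ define
$$
x_j=(2j-1)\pi,\qquad y_{j+1}-y_j=\frac{2\pi}\kappa\Big(\lceil c_4^{-1/4}\rceil+\sigma_j+\frac16\Big),\qquad j\in\Z,
$$
and the gates $\mathcal G_j=\{x_j\}\times[y_j-1,y_j+1]$. The distance between consecutive gates is comparable to $\mu^{-1/2}$.

\begin{lemma}\label{calib}
For small $\mu$ there are Lipschitz functions $S_j$ on $\R^2$, smooth off finitely many vertical lines, with the following properties.

$(i)$ $|\nabla S_j|\le\varrho+C\mu^2$. For $|x-2\pi j|<5\pi/4$, $\nabla S_j=(2|\sin\frac x2|,v_0)+O(\mu)$.

$(ii)$ Any $z\in\mathcal G_j$ and $z'\in\mathcal G_{j+1}$ are joined by a path with
$$
\int\varrho|dz|\le S_j(z')-S_j(z)+C\mu^{3/2}.
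$$

$(iii)$ $(S_{j-1}-S_j)(x_j,y)=8-\mu|\mathcal M|\cos\kappa(y-y_j)$.
\end{lemma}

\begin{proof}
Let $b(x)=2|\sin\frac x2|$ for $|x|\le5\pi/4$ and $b(x)=0$ otherwise. Note that $\dot x_*=2\sin(x_*/2)$. Define $\tilde\psi(0)=0$ and
\begin{align*}
\tilde\psi(x_*(t))&=\int_{-\infty}^te^{i\varpi(t'-t)}f(t')\,dt',\\
\tilde\psi(x_*(t)-2\pi)&=-\se(-2\pi)\int_t^\infty e^{i\varpi(t'-t)}f(t')\,dt' .
\end{align*}
For $|x|\le5\pi/4$ we have $|\tilde\psi|\le|x|/6$ and $b\tilde\psi'+i\varpi\tilde\psi=b\,\se'$, so $\tilde\psi$ is Lipschitz. On this interval put $\psi=(\se-\tilde\psi)/(i\varpi)$. Then
$$
b\psi'+i\varpi\psi=\se,\qquad\psi(\pi)-\se(2\pi)\psi(-\pi)=\mathcal M .
$$
Put $\psi=\se/(i\varpi)$ for $|x|\ge7\pi/4$ and interpolate linearly in between. Set
$$
S_j=v_0y+\int_0^{x-2\pi j}b+\mu\,{\rm Re}\big(e^{i\kappa y}\se(2\pi j)\psi(x-2\pi j)\big).
$$
Item $(iii)$ follows from the choice of the $y_j$.

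The equation for $\psi$ gives $|\nabla S_j|^2=\varrho^2+O(\mu^2)$ for $|x-2\pi j|<5\pi/4$. For $|x-2\pi j|>7\pi/4$ we have $|\nabla S_j|^2=\varrho^2-4\sin^2\frac x2+O(\mu^2)$. In between, $|\nabla S_j|^2=v_0^2+O(\mu)<\varrho^2$. This proves $(i)$.

For $(ii)$, follow the field $(2|\sin\frac x2|,v_0)$ forward from $z$ and backward from $z'$ up to the middle height. The two endpoints are exponentially close in $\mu^{-1/2}$, and we join them by a segment. The two arcs have length $O(\mu^{-1/2})$ and make an angle $O(\mu)$ with $\nabla S_j$. So along them $\varrho|dz|=dS_j+O(\mu^2)|dz|$.
\end{proof}

\begin{proposition}\label{itin}
Let $c_4$ and then $\e$ be small. For every $\sigma$ and $N$ there is a solution of the system \eqref{slow} with times $t_{-N}<\dots<t_N$ such that $z(t_j)\in\mathcal G_j$. It satisfies $|\eta_n|\le C'w_n$ and $1/C'\le t_{j+1}-t_j\le C'$, and $z$ has length at most $C'$ on $[t_j,t_{j+1}]$.
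\end{proposition}

\begin{proof}
Let $L$ be the Lagrangian \eqref{L} of \eqref{slow}, with $v_*$ larger than $\sup\varrho$ and all $|\bar\nu_n|$, and put $\mathcal L=L+v_0^2/2$. In the maximum in \eqref{L}, test with $\eta=0$ and with $\eta=(\varrho\dot z/|\dot z|,0,\dots,0)$. By \eqref{small},
\begin{equation}\label{lower}
\mathcal L\ge\tfrac12\varrho^2-\mu^2\ge1/C,\qquad\varrho|\dot z|\le\mathcal L+\mu^2\le(1+C\mu^2)\mathcal L .
\end{equation}
Conversely,
\begin{equation}\label{upper}
\mathcal L\le(1+C\mu^2)\varrho|\dot z|\qquad\text{if }|\dot z|=\varrho\text{ and }\dot q_n=\bar\nu_n\text{ for }n\ge2 .
\end{equation}
Minimize $\int_{t_{-N}}^{t_N}\mathcal L\,dt$ over all times $t_{-N}<\dots<t_N$ and all curves $q$ with $z(t_j)\in\mathcal G_j$. Along a minimizing sequence, the total time is bounded by \eqref{lower}, and $\int|\dot q|^2$ is bounded by the quadratic growth of $L$. In particular, consecutive times stay apart. By periodicity and lower semicontinuity a minimizer exists. Write $z_j=z(t_j)$, and let $\mathcal A_j$ be the action on $[t_j,t_{j+1}]$.

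\smallskip
{\em Step 1: comparison.} Replace the piece between $z_j$ and $z_{j+1}$ by the path of Lemma \ref{calib}$(ii)$, traversed as in \eqref{upper}. Shift the rest of the curve in time, which does not change its action. Then restore the continuity of the $q_n$, $n\ge2$, by applying Lemma \ref{min}$(ii)$ to the rest of the curve. By \eqref{small}, this last operation costs at most $C\mu^2$, however long the rest is. Minimality gives
$$
\mathcal A_j\le S_j(z_{j+1})-S_j(z_j)+C\mu^{3/2}\le C\mu^{-1/2}.
$$
By \eqref{lower}, the duration and the length of each piece are thus at most $C\mu^{-1/2}$. Together with Lemma \ref{calib}$(i)$ this yields
\begin{gather}
\mathcal A_j\ge S_j(z_{j+1})-S_j(z_j)-C\mu^{3/2},\label{Alow}\\
\int_{t_j}^{t_{j+1}}\big(|\nabla S_j||\dot z|-\nabla S_j\cdot\dot z\big)\,dt\le C\mu^{3/2}.\label{excess}
\end{gather}
On the exceptional vertical lines one may use one-sided derivatives, since $\dot x=0$ almost everywhere there.

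\smallskip
{\em Step 2: the constraints are inactive.} Let $|j|<N$. Replace in the same way the two pieces adjacent to $z_j$ by paths through the centre $(x_j,y_j)$ of the gate. Comparing with \eqref{Alow}, we get
$$
(S_{j-1}-S_j)(z_j)\le(S_{j-1}-S_j)(x_j,y_j)+C\mu^{3/2}.
$$
By Lemma \ref{calib}$(iii)$, $|y(t_j)-y_j|\le C\mu^{1/4}$.

Follow $z$ from $z_j$ forward over an arc of length $1/2$. By \eqref{excess}, its unit tangent differs from $\nabla S_j/|\nabla S_j|$ by $O(\mu^{3/4})$ in $L^2$ with respect to arclength. The first component of $\nabla S_j$ is at least $1$ there. So the arc ends in $\{x>x_j\}$. Likewise, the backward arc of length $1/2$ ends in $\{x<x_j\}$. Both arcs lie in $\{|y-y_j|<3/4\}$. Hence every curve uniformly close to $z$ also meets $\mathcal G_j$ along these arcs. It follows that $q$ is a critical curve of the action, without constraints, on $(t_{-N},t_N)$.

\smallskip
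{\em Step 3: the momenta.} For $n\ge2$, Lemma \ref{min}$(i)$ gives $|\eta_n|\le C'w_n$. Let $\Xi=C\mu^{-1/2}$ be the above bound for $\mathcal A_j$. For small $\e$ we may test \eqref{L} with $\eta=(\Xi\dot z/|\dot z|,0,\dots,0)$, which gives $\mathcal L\ge\Xi|\dot z|-\Xi^2/2$. Since each piece has length at least $2\pi$, it follows that $t_{j+1}-t_j\ge1/\Xi$. Hence $|\dot z|\le C'$ on a subset of $[t_j,t_{j+1}]$ of positive measure.

By \eqref{slow} and \eqref{small}, $L$ differs by at most $\mu^2$ from a function $\sum_nL_n(\dot q_n)-V$, where $0\le L_n(v)\le2v^2$ for $n=0,1$. By convexity,
$$
\pm\eta_n\le L(q,\dot q\pm e_n)-L(q,\dot q)\le C',\qquad n=0,1,
$$
on that subset. As $|\dot\eta_n|\le C'$ and $t_{j+1}-t_j\le C'$, we get $|\eta_0|+|\eta_1|\le C'$ everywhere. For small $\e$ the momentum is therefore interior to the box, and the minimizer solves Hamilton's equations.
\end{proof}

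\noindent{\em Proof of Theorem \ref{T3}.}
Let $\mathcal K$ be the set of values $u(0)$ of the solutions on $\R$ which satisfy $c_n/4\le\gamma_n(u(t))\le4c_n$ for all $n$ and $t$. It is invariant, and it is compact in $H^s$ by Ascoli's theorem. Two such solutions satisfy
$$
\Big|\frac d{dt}\|u-\tilde u\|_0^2\Big|\le\|\partial_x(u+\tilde u)\|_{L^\infty}\|u-\tilde u\|_0^2 .
$$
Since the $L^2$ and $H^s$ topologies agree on $\mathcal K$, the equation defines a continuous flow on $\mathcal K$. We keep the rescaled time, which does not affect the positivity of the entropy.

Normalize the solutions of Proposition \ref{itin} by $t_0=0$. In the variables of Theorem \ref{NF} they satisfy $|p_n|\le C'\e w_n$, and $\Psi$ maps them to solutions of the truncated system. By \eqref{Psi}, $\Psi$ changes $\phi_n$ by $\nu_n+O(\e)$. As $k^1\cdot\nu=k^2\cdot\nu=0$, it changes $z$ only by $O(\e)$. Now let $N\to\infty$ and use Lemma \ref{limit}. For every $\sigma$ we obtain an orbit $u^\sigma$ in $\mathcal K$, a continuous lift $z^\sigma$ of its two slow angles, and times $t_j^\sigma$ with $t_0^\sigma=0$, such that
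$$
1/C'\le t_{j+1}^\sigma-t_j^\sigma\le C',\qquad|z^\sigma(t)-(x_j,y_j^\sigma)|\le C'\quad\text{on }[t_j^\sigma,t_{j+1}^\sigma].
$$
We keep this value of $C'$ fixed.

The angles $\phi_0,\dots,\phi_3$ are uniformly continuous on $\mathcal K$. So there is $\delta>0$ such that, as long as two orbits stay within distance $\delta$, the difference of their lifts $z$ varies by at most $1$. Suppose that $u^\sigma$ and $u^{\sigma'}$ stay within distance $\delta$ on $[0,C'm]$, where $m\ge1$. Then $|z^\sigma-z^{\sigma'}|\le2C'+1$ on this interval. For $0\le j\le m$, evaluation at $t_j^\sigma$ gives an index $j'$ with
$$
|(x_j,y_j^\sigma)-(x_{j'},y_{j'}^{\sigma'})|\le4C'+1 .
$$
The first component bounds $|j-j'|$, and the second then bounds $|y_j^\sigma-y_j^{\sigma'}|$. Thus there is an integer $m_0$, independent of $m$, $\sigma$, and $\sigma'$, such that
$$
\Big|\sum_{0\le i<j}(\sigma_i-\sigma_i')\Big|<m_0,\qquad0\le j\le m .
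$$
Take $m=m_0n$ and consider only sequences which are constant on each block $[m_0i,m_0(i+1))$. For these, the last inequality forces $\sigma=\sigma'$ on $[0,m)$. Hence $\mathcal K$ contains $2^n$ orbits which are pairwise $\delta$-separated on $[0,C'm_0n]$, for every $n$. The topological entropy is therefore at least $(\log2)/(C'm_0)$. \hfill$\square$

\medskip
\noindent{\em Proof of Theorem \ref{T2}.}
Rescaling $u$ and $t$, we may assume that $a_1+a_2=1$. For an integer $j\ge1$ set $u(t,x)=j\,v(j^2t,jx)$. Then $u$ solves \eqref{KKD} if and only if $v$ solves the same equation with depths $j\delta_1$ and $j\delta_2$. This is the equation of Theorem \ref{T3} with
$$
m_k=\sum_{i=1,2}\frac{2a_ik\,\theta_i^k}{1-\theta_i^k},\qquad\theta_i=e^{-2j\delta_i},\qquad k\ge1 .
$$
As $j\to\infty$ we have $\theta_1\to0$ and $\theta_2/\theta_1\to0$. Hence $m_1\to0$ and $m_2/m_1^2\to1/a_1>1$. Moreover, for large $j$, $0<m_k\le(4\theta_1)^k\le(2m_1/a_1)^k$. So Theorem \ref{T3} applies for large $j$, with $\Lambda$ depending only on $a_1$. The map $v\mapsto j\,v(j\,\cdot)$ is continuous and injective on $H^s_{r,0}$, and it conjugates the two flows up to a linear change of time. It carries the set of Theorem \ref{T3} to the required set $\mathcal K$. \hfill$\square$

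\end{document}
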